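\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[left=2.7cm,right=2.7cm,top=2.4cm,bottom=2.5cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{{\mathbb R}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\fpl}{(-\Delta)_p^s\,}
\newcommand{\dd}{{\rm d}_\Omega}
\newcommand{\X}{\mathcal X}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Pc}{\mathcal P}
\newcommand{\E}{\mathcal E}

\title[Fractional $p$-Laplacian in Lipschitz domains]{Fine boundary regularity for the fractional $p$-Laplacian in Lipschitz domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

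\begin{abstract}
We consider weak solutions of $s$-fractional $p$-Laplace equations with bounded right-hand side which vanish outside a Lipschitz domain. For all $p\in(1,\infty)$ and $s\in(0,1)$, and for any Lipschitz constant, we prove that the quotient of a possibly sign-changing solution by a positive one is H\"older continuous up to the boundary. In particular, solutions of the Dirichlet problem are H\"older continuous multiples of the torsion function. For $p\ge2$ the result holds for measurable kernels in two-sided corkscrew domains. H\"older continuity of quotients in rough domains was known for positive solutions of the homogeneous equation in sufficiently flat Reifenberg domains, when $2\le p<2/(1-s)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec1}

\subsection{Main result}
Let $N\ge2$, $p>1$, $s\in(0,1)$, and let $\Omega\subset\R^N$ be a bounded Lipschitz domain. This paper is about the boundary behavior of the weak solution of
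\begin{equation}\label{dir}
\begin{cases}
\fpl u=f & \text{in $\Omega$}\\
u=0 & \text{in $\R^N\setminus\Omega$,}
\end{cases}
\end{equation}
where $f\in L^\infty(\Omega)$. Denote by $\dd$ the distance from $\R^N\setminus\Omega$. If $\partial\Omega$ is of class $C^{1,1}$, then $u/\dd^s$ is H\"older continuous in $\overline\Omega$, by \cite{IMS1} for $p\ge2$ and by \cite{IM} for $p<2$. In a Lipschitz domain no power of $\dd$ can play this role, because the rate of vanishing at a corner depends on the corner. We use as a weight the \emph{torsion function} $\tau$, that is, the solution of \eqref{dir} with $f=1$.

\begin{theorem}\label{main}
Let $p>1$, $s\in(0,1)$, and let $\Omega\subset\R^N$ be a bounded Lipschitz domain. There are $\alpha\in(0,1)$ and $C>0$, depending on $N$, $p$, $s$, $\Omega$, such that for every $f\in L^\infty(\Omega)$ the weak solution $u$ of \eqref{dir} satisfies $u/\tau\in C^\alpha(\overline\Omega)$ and
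\[\Big\|\frac u\tau\Big\|_{C^\alpha(\overline\Omega)}\le C\|f\|_{L^\infty(\Omega)}^{\frac1{p-1}}.\]
\end{theorem}

This follows from a local statement, valid for more general operators. Set $J(t)=|t|^{p-2}t$ and, in the weak sense specified in Section \ref{sec2},
\[Lu(x)=2\,{\rm P.V.}\int_{\R^N}J(u(x)-u(y))\,k(x,y)\,dy,\]
where $k$ is measurable and, for some $\Lambda\ge1$,
\begin{equation}\label{ker}
k(x,y)=k(y,x),\qquad \Lambda^{-1}\le k(x,y)|x-y|^{N+ps}\le\Lambda.
\end{equation}
The choice $k=|x-y|^{-N-ps}$ gives $\fpl$. Let $\Omega$ be an open set with $0\in\partial\Omega$. We work under either of the following hypotheses:
\begin{itemize}[leftmargin=1.3cm]
\item[$(H_1)$] $p\ge2$, and there is $\kappa\in(0,1)$ such that, for all $x_0\in\partial\Omega\cap B_1$ and $r\in(0,1]$, each of the sets $B_r(x_0)\cap\Omega$, $B_r(x_0)\setminus\Omega$ contains a ball of radius $\kappa r$ (two-sided corkscrew condition);
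\item[$(H_2)$] $1<p<2$, $k(x,y)$ depends only on $x-y$, and $\Omega\cap B_2=\{x_N>\Psi(x')\}\cap B_2$ for some $\Psi:\R^{N-1}\to\R$ with Lipschitz constant $\ell$.
\end{itemize}
A Lipschitz epigraph satisfies the corkscrew condition with $\kappa=\kappa(\ell)$, so the fractional $p$-Laplacian in a Lipschitz domain is covered for every $p>1$. By \emph{the data} we mean $N$, $p$, $s$, $\Lambda$, and $\kappa$ or $\ell$. The size of a function is measured by
\begin{equation}\label{mass}
P(u,x,r)=\int_{\R^N}\frac{|u(y)|^{p-1}}{(r+|x-y|)^{N+ps}}\,dy,\qquad M(u,x,r)=\big(r^{ps}P(u,x,r)\big)^{\frac1{p-1}},
\end{equation}
and for a ball $B$ we let $\X(B)$ be the set of measurable $u:\R^N\to\R$ with $u\in W^{s,p}_{\rm loc}(B)$ and $P(u,0,1)<\infty$.

\begin{theorem}\label{loc}
Assume $(H_1)$ or $(H_2)$, and let $K\ge1$. Let $u,v\in\X(B_2)$ vanish in $B_2\setminus\Omega$ and solve $Lu=f$, $Lv=g$ in $\Omega\cap B_2$, with
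\begin{gather}
|f|\le1,\qquad M(u,0,1)\le1,\label{hu}\\
v\ge0\ \text{ in $\R^N$},\qquad -K\min\{1,v^{p-1}\}\le g\le K,\qquad K^{-1}\le M(v,0,1)\le K.\label{hv}
\end{gather}
Then $v>0$ in $\Omega\cap B_{1/2}$, and there are $\alpha\in(0,1)$, $C>0$, depending on the data and $K$, such that
\[\Big\|\frac uv\Big\|_{C^\alpha(\overline{\Omega\cap B_{1/2}})}\le C.\]
\end{theorem}

No sign condition is imposed on $u$, and the values of $u$ and $v$ outside $B_2$ may be unrelated and unbounded. For positive solutions of the homogeneous equation the estimate takes the usual form.

\begin{corollary}\label{bhp}
Assume $(H_1)$ or $(H_2)$. Let $u,v\in\X(B_2)$ be nonnegative in $\R^N$ and nontrivial, vanish in $B_2\setminus\Omega$, and solve $Lu=Lv=0$ in $\Omega\cap B_2$. Then there are $\alpha\in(0,1)$, $C>0$, depending only on the data, such that
\[\Big|\log\frac{u(x)}{v(x)}-\log\frac{u(y)}{v(y)}\Big|\le C|x-y|^\alpha\quad\text{for all $x,y\in\Omega\cap B_{1/2}$.}\]
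\end{corollary}

\subsection{Related results}
For the fractional Laplacian, H\"older continuity of $u/\dd^s$ in smooth domains is due to Ros-Oton and Serra \cite{ROS}. In Lipschitz domains, comparability of positive solutions and H\"older continuity of their quotient were proved by Bogdan \cite{Bo}. See \cite{BKK} for arbitrary open sets, and \cite{ROS2} for operators in non-divergence form with measurable coefficients.

For the local $p$-Laplacian, the corresponding results in Lipschitz domains are those of Lewis and Nystr\"om \cite{LN07,LN10}, who obtained comparability first and H\"older continuity of the quotient later. A central tool there is the \emph{fundamental inequality} $|\nabla v|\simeq v/\dd$, which controls the ellipticity of the linearized operator.

For $\fpl$ with $p\ne2$, H\"older continuity of a single solution up to the boundary is proved in \cite{IMS,KKP}, with sharper exponents for Reifenberg flat domains in \cite{BKS} and for Lipschitz domains in \cite{BQ}. The latter paper also studies the rate of vanishing at the vertex of a cone. The results on $u/\dd^s$ in \cite{IMS1,IM} need a $C^{1,1}$ boundary, since their barriers are deformations of $\dd^s$. Ataei \cite{At} proved a global comparison estimate for solutions with comparable exterior data.

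The closest result to ours, and to our knowledge the best available, is that of Nystr\"om \cite[Theorem 1.1]{Ny}. It gives the conclusion of Corollary \ref{bhp} for $\fpl$ when $2\le p<2/(1-s)$ and $\Omega$ is Reifenberg flat with a sufficiently small constant. Flatness is used there to approximate solutions by the half-space profile, and the range of $p$ is that of the interior $C^{1,\alpha}$ estimate of \cite{GJS}. Such domains satisfy $(H_1)$, so Corollary \ref{bhp} contains that theorem. Our results remove the flatness assumption and both restrictions on $p$ in Lipschitz domains. They also allow measurable kernels, bounded right-hand sides, and a sign-changing numerator.

Our exponent $\alpha$ is not explicit, and our constants are not uniform as $s\to1$. For $p<2$ the proof uses the graph structure of $\partial\Omega$, and we make no claim about general corkscrew domains in that range.

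\subsection{Motivations and applications}
We point out two direct consequences, proved at the end of Section \ref{sec6}.
\begin{itemize}[leftmargin=1cm]
\item[$(a)$] \emph{Uniqueness in epigraphs.} Let $\Omega$ be any Lipschitz epigraph and $p>1$. Up to a positive factor, there is at most one nontrivial $u\ge0$, belonging to $\X(B)$ for all balls $B$, which solves $\fpl u=0$ in $\Omega$ and vanishes in $\Omega^c$.
\item[$(b)$] \emph{Weighted spaces.} Let $\Omega$ be a bounded Lipschitz domain, and let $C^0_\tau(\overline\Omega)$ be the space of functions $u$ with $u/\tau\in C^0(\overline\Omega)$. The solution map of \eqref{dir} sends bounded subsets of $L^\infty(\Omega)$ to relatively compact subsets of $C^0_\tau(\overline\Omega)$. A nontrivial solution $u\ge0$ with $f\ge-Cu^{p-1}$ lies in the interior of the positive cone of this space. In smooth domains, these two properties of the weight $\dd^s$ underlie the variational and topological applications described in \cite{IM}.
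\end{itemize}

\subsection{Sketch of the proof}
The starting point is the idea of Iannizzotto, Mosconi, and Squassina \cite{IMS1}, in the form given to it by Iannizzotto and Mosconi \cite{IM}. Suppose that $u$ lies above a multiple of a reference function. Then the \emph{excess} of $u$ on a ball at some distance acts as a source term, and improves the bound near the boundary point. The improvement is iterated on shrinking balls, with control of the tails, as in \cite{ROS}. For $p<2$, the singular factor $|t|^{p-2}$ in the tails is integrated across the level sets of the reference function, which is the coarea argument of \cite{IM}.

In a rough domain we take as reference a positive solution $v$, and no barrier is available to turn the excess into a pointwise gain. We replace barriers by the following principle (Proposition \ref{key}). Given two normalized solutions $U$, $V$, let $\E$ be the contribution to $LU-LV$ of the points outside $B_2$. Then, for $p\ge2$,
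\begin{equation}\label{idea}
\begin{cases}
U-V\le\eps & \text{in $B_2$}\\
\E\ge C_0\,\eps & \text{in $B_{3/2}\cap\{U>V\}$}
\end{cases}
\quad\Longrightarrow\quad U\le V\ \text{ in $B_1$.}
\end{equation}
The linear dependence on $\eps$ is what produces a H\"older modulus for the quotient. A Sobolev inequality for the linearized kernel would be the natural way to get it, but that kernel degenerates. The main new point is that \eqref{idea} needs \emph{no lower bound} on the linearized kernel. We view $\E$ as an absorption term, as in energy methods for dead cores \cite{ADS}, and separate short from long interactions, as is customary for jump processes (see for instance \cite{BBCK}). Short interactions are small because $s<1$, and long ones are absorbed by $\E$.

For $p<2$ the linearized kernel is singular where $v(x)=v(y)$, and \eqref{idea} holds if $U$ is a multiple of a function $v$ whose level sets do not concentrate. So we construct one solution with $\partial_Nv\ge c\,v/r$ in every boundary ball of radius $r$. This is a one-sided version of the fundamental inequality of \cite{LN07,LN10}, where invariances of the equation are also used to obtain monotonicity. Here, comparison with translates for an auxiliary operator gives $\partial_Nv\ge v$. Then \eqref{idea}, applied to $v$ and its translates, improves this bound from each scale to the next. No gradient regularity is used.

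\subsection{Plan of the paper}
Section \ref{sec2} contains definitions and preliminary estimates. The principle \eqref{idea} is proved in Section \ref{sec3}, and applied in Section \ref{sec4} to estimate positive solutions. The monotone solution for $p<2$ is built in Section \ref{sec5}. Section \ref{sec6} contains the oscillation estimate and the proofs of the main results. Some algebraic inequalities are gathered in Appendix \ref{appa}.

\medskip
\noindent
{\bf Notations.} We write $x=(x',x_N)$, $B_r=B_r(0)$, $t_\pm=\max\{\pm t,0\}$, and
\[p_*=\min\{1,p-1\},\qquad \delta u=u(x)-u(y),\qquad d\mu=k(x,y)\,dx\,dy.\]
Suprema and inequalities between measurable functions are meant almost everywhere. The positive constants $c$, $C$ may vary from line to line.

\section{Preliminaries}\label{sec2}

\subsection{Functional setting}
For an open set $G$, $W^{s,p}_0(G)$ is the space of functions in $W^{s,p}(\R^N)$ vanishing a.e.\ in $G^c$. Let $B$ be a ball, $u\in\X(B)$, and $f\in L^\infty(\Omega\cap B)$. We say that $Lu=f$ in $\Omega\cap B$ if
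\[\langle Lu,\varphi\rangle:=\iint_{\R^N\times\R^N}J(\delta u)\,\delta\varphi\,d\mu=\int f\varphi\,dx\]
for all $\varphi\in W^{s,p}_0(\Omega)$ with compact support in $B$. Inequalities are tested with $\varphi\ge0$. When $\Omega$ has exterior corkscrews at all boundary points, the fractional Hardy inequality shows that smooth test functions compactly supported in $\Omega\cap B$ give the same notion. The solution of \eqref{dir} is sought in $W^{s,p}_0(\Omega)$. The class of kernels \eqref{ker} is invariant under translations and dilations.

The function $r\mapsto P(u,x,r)$ is nonincreasing. If $\rho\le R$ and $|x-\bar x|\le HR$, then
\begin{equation}\label{shift}
C^{-1}P(u,\bar x,R)\le P(u,x,\rho)\le C(R/\rho)^{N+ps}P(u,\bar x,R),
\end{equation}
with $C=C(N,p,s,H)$. We will use this without further mention.

\subsection{Local estimates}
The only regularity results that we quote are the following. They are \cite[Theorems 1.1, 1.2]{DKP} for $K=0$, and are contained in \cite[Sections 6, 8]{Co} in general. For $ps>N$ they follow from the Caccioppoli inequality and Morrey's embedding. The tail appearing in those papers is bounded by a multiple of $M$.

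\begin{proposition}\label{known}
There are $\gamma\in(0,1)$, $C>0$, depending on $N$, $p$, $s$, $\Lambda$, such that for all $u\in\X(B_{2r}(x))$ and $K\ge0$:
\begin{enumerate}[label=$(\roman*)$]
\item if $u\ge0$ and $Lu\le K$ in $B_{2r}(x)$, then
\[\sup_{B_{r/2}(x)}u\le C\Big[\Big(r^{-N}\int_{B_r(x)}u^p\,dy\Big)^{\frac1p}+M(u,x,r)+(Kr^{ps})^{\frac1{p-1}}\Big];\]
\item if $|Lu|\le K$ in $B_{2r}(x)$, then $u$ is continuous there, and for all $y\in B_{r/2}(x)$
\[|u(x)-u(y)|\le C\Big(\frac{|x-y|}r\Big)^\gamma\Big[\sup_{B_r(x)}|u|+M(u,x,r)+(Kr^{ps})^{\frac1{p-1}}\Big].\]
\end{enumerate}
\end{proposition}

\begin{lemma}\label{sup}
Let $\Omega$ be open, and let $u\in\X(B_{3r}(x))$ vanish in $B_{3r}(x)\setminus\Omega$ and satisfy $|Lu|\le K$ in $\Omega\cap B_{3r}(x)$. Then, with $C=C(N,p,s,\Lambda)$,
\[\sup_{B_{2r}(x)}|u|\le C\big[M(u,x,r)+(Kr^{ps})^{\frac1{p-1}}\big].\]
\end{lemma}
\begin{proof}
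We may take $x=0$, $r=1$, and it suffices to bound $u_+$. Let $\varphi\ge0$ be a bounded test function supported in $B_3$, and set $h=\min\{u_+/\eps,1\}$. Then $\varphi h\in W^{s,p}_0(\Omega)$. Assuming $u(x)\ge u(y)$ and distinguishing the sign of $u(y)$, one checks that
\[J(\delta u)\,\delta(\varphi h)\ge\max\{h(x),h(y)\}\,J(\delta u_+)\,\delta\varphi.\]
Letting $\eps\to0$ we get $Lu_+\le K$ in all of $B_3$. In particular $u_+$ is locally bounded in $B_3$.

Set $d(y)=5/2-|y|$ and $S=\sup_{B_{5/2}}d^{N/(p-1)}u_+<\infty$. Apply Proposition \ref{known} $(i)$ with center $y\in B_{5/2}$ and radius $d(y)/2$. By $u_+^p\le(\sup u_+)u_+^{p-1}$ and Young's inequality, for every $\theta>0$
\[\sup_{B_{d(y)/4}(y)}u_+\le\theta\sup_{B_{d(y)/2}(y)}u_++C_\theta\,d(y)^{-\frac N{p-1}}\big[M(u,0,1)+K^{\frac1{p-1}}\big].\]
Hence $S\le C\theta S+C_\theta[M(u,0,1)+K^{1/(p-1)}]$, and we choose $\theta$ small.
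\end{proof}

\subsection{Level sets of increasing functions}
Let $m\in(0,1]$, and let $B$ be a ball of radius $R$. We say that $v\ge0$ is \emph{$m$-increasing in $B$} if
\[v(x+he_N)\ge e^{mh/R}\,v(x)\quad\text{whenever $h>0$ and $x,\,x+he_N\in B$.}\]
The next lemma replaces the coarea computation of \cite[Section 5]{IM}.

\begin{lemma}\label{lev}
Let $v$ be $m$-increasing in a ball $B$ of radius $R$, and let $t\ge0$, $q\in(0,1)$, $\rho\in(0,2R]$, $x\in\R^N$. Then, with $C=C(N,q)$,
\begin{equation}\label{lev1}
\int_{B\cap B_\rho(x)\cap\{v>0\}}\Big|\frac t{v(y)}-1\Big|^{-q}dy\le C\rho^N\Big(\frac{m\rho}R\Big)^{-q}.
\end{equation}
In particular, if $1<p<2$, then with $C=C(N,p)$
\begin{equation}\label{lev2}
\int_{B\cap\{v>0\}}|t-v|^{p-2}\,v\,dy\le Cm^{p-2}R^N\sup_Bv^{p-1}.
\end{equation}
\end{lemma}
\begin{proof}
Let $G_\sigma$ be the part of the domain of integration where $|t/v-1|<\sigma$. If $\sigma\le1/2$, the values of $v$ at two points of $G_\sigma$ have ratio at most $(1+\sigma)/(1-\sigma)\le e^{4\sigma}$. So $G_\sigma$ meets each vertical line in a set of diameter at most $4\sigma R/m$. By Fubini's theorem,
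\[|G_\sigma|\le C\rho^N\min\{1,\sigma R/(m\rho)\},\]
and this is trivially true for $\sigma>1/2$ as well. Integrating against $q\sigma^{-q-1}d\sigma$ gives \eqref{lev1}. For \eqref{lev2}, take $q=2-p$ and $\rho=R$.
\end{proof}

\section{Comparison through the exterior excess}\label{sec3}

In this section $\Omega$ is any open set, and the symmetric kernel $k$ is only required to satisfy
\[0\le k(x,y)\le\Lambda|x-y|^{-N-ps}.\]
Constants depend on $N$, $p$, $s$, $\Lambda$. Let $B=B_{2r}(x_0)$. For $A>0$, we denote by $\Sc(x_0,r,A)$ the set of all $U\in W^{s,p}(B)\cap\X(B)$ which are a.e.\ constant in $B\setminus\Omega$ and solve $LU=f$ in $\Omega\cap B$, with
\[\sup_B|U|\le A,\qquad M(U,x_0,r)\le A,\qquad |f|\le A^{p-1}r^{-ps}.\]
A constant function $t$ belongs to $\Sc(x_0,r,C|t|)$. We first show that the energy density of such a function is controlled by the linearized form.

\begin{lemma}\label{ene}
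Let $p\ge2$, $B=B_2$, $U\in\Sc(0,1,1)$, and $\Gamma_U(x)=\int_B|\delta U|^pk(x,y)\,dy$. Then, for every bounded $\psi\in W^{s,p}_0(B_{7/4})$ with $\psi\ge0$,
\begin{equation}\label{ene1}
\int_B\Gamma_U\psi^2\,dx\le C\iint_{B\times B}|\delta U|^{p-2}|\delta\psi|^2\,d\mu+C\int_B\psi^2\,dx.
\end{equation}
Moreover, $\int_{B_{3/2}}\Gamma_U\,dx\le C$.
\end{lemma}
\begin{proof}
Let $\tilde U$ be $U$ minus its constant value in $B\setminus\Omega$ (take $\tilde U=U$ if this set is null). Then $|\tilde U|\le2$ in $B$, and $\tilde U\psi^2$ is an admissible test function. The right-hand side of the equation and the interactions with $B^c$ contribute at most $C\int\psi^2$. In $B\times B$ we write
\[\delta(\tilde U\psi^2)=\frac{\psi(x)^2+\psi(y)^2}2\,\delta U+\frac{\tilde U(x)+\tilde U(y)}2\,(\psi(x)+\psi(y))\,\delta\psi,\]
and find
\[\int_B\Gamma_U\psi^2\,dx\le2\iint_{B\times B}|\delta U|^{p-1}(\psi(x)+\psi(y))|\delta\psi|\,d\mu+C\int_B\psi^2\,dx.\]
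Young's inequality gives \eqref{ene1}. Now take $\psi=\zeta^{p/2}$, where $\zeta$ is a Lipschitz cut-off function between $B_{3/2}$ and $B_{7/4}$. By \eqref{ei3}, for every $\theta>0$
\[|\delta U|^{p-2}|\delta\psi|^2\le\theta|\delta U|^p\big(\psi(x)^2+\psi(y)^2\big)+C_\theta|\delta\zeta|^p.\]
The last assertion follows from \eqref{ene1} for $\theta$ small.
\end{proof}

Let $U,V\in W^{s,p}(B)\cap\X(B)$ be bounded in $B=B_{2r}(x_0)$, with $LU=f$ and $LV=g$ in $\Omega\cap B$. We set
\[z=U-V,\qquad F(x,y)=J(\delta U)-J(\delta V),\]
and define the \emph{exterior excess} at $x\in\Omega\cap B_{3r/2}(x_0)$ by
\begin{equation}\label{exc}
\E(x)=g(x)-f(x)+2\int_{B^c}F(x,y)\,k(x,y)\,dy.
\end{equation}
If $z(x)>0$, then $\delta V\le\delta U+z(y)$, and so
\begin{equation}\label{Flow}
F(x,y)\ge J(\delta U)-J(\delta U+z(y)).
\end{equation}
Thus the points outside $B$ where $V>U$ increase $\E$.

\begin{proposition}\label{key}
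There is $C_0=C_0(N,p,s,\Lambda)$ with the following property. Let $U$, $V$ be as above, with $U\le V$ in $B\setminus\Omega$, and suppose that
\[\E\ge Tr^{-ps}\quad\text{in $B_{3r/2}(x_0)\cap\{U>V\}$.}\]
Assume that, for some $A,\eps>0$, one of the following holds:
\begin{itemize}[leftmargin=1cm]
\item[$(a)$] $U,V\in\Sc(x_0,r,A)$, $U-V\le\eps$ in $B$, and $T\ge C_0A^{p-1}(\eps/A)^{p_*}$;
\item[$(b)$] $p<2$, $U=\lambda v$ with $\lambda\ne0$, the function $v$ is $m$-increasing in $B$, $v\le A$ and $U-V\le\eps v$ in $B$, and $T\ge C_0(|\lambda|m)^{p-2}\eps A^{p-1}$.
\end{itemize}
Then $U\le V$ in $B_r(x_0)$.
\end{proposition}
\begin{proof}
By scaling and homogeneity we take $x_0=0$, $r=1$, $A=1$. Set $\omega=z_+/\eps$, so that $0\le\omega\le1$ in $B=B_2$, and $\omega\le v$ in case $(b)$. Let $\Gamma=\Gamma_U+\Gamma_V$ if $p\ge2$, and $\Gamma=0$ if $p<2$. For $j\ge0$ set
\[R_j=1+2^{-j-1},\qquad\rho_j=2^{-\frac{3j+4}{1-s}}\le2^{-j-4},\qquad Y_j=\int_{B_{R_j}}(\omega+\Gamma\omega^2)\,dx.\]
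By Lemma \ref{ene}, $Y_0\le C$. We shall prove that $Y_j\to0$, which gives the conclusion.

Fix $j$, and write $\rho=\rho_j$. Let $\eta:\R^N\to[0,1]$ be equal to $1$ in $B_{R_{j+1}}$, vanish for $|x|\ge R_j-2^{-j-3}$, and have Lipschitz constant $2^{j+3}$. If $|x-y|<\rho$ and $\delta\eta\neq0$, then both $x$ and $y$ lie in $B_{R_j}$. Moreover
\begin{equation}\label{key0}
4^{j+3}\rho^{1-s}=4\cdot2^{-j}.
\end{equation}
The function $\omega\eta^2$ vanishes outside $\Omega$. Testing both equations with it and subtracting, we get
\begin{equation}\label{key1}
\iint_{B\times B}F\,\delta(\omega\eta^2)\,d\mu+T\int_B\omega\eta^2\,dx\le0.
\end{equation}

\emph{Step 1: an energy estimate.} We claim that
\begin{equation}\label{key2}
C_0\int_B\omega\eta^2\,dx+\mathcal D\le C2^{-j}Y_j+\int_B\omega(x)\eta(x)^2\int_{B\setminus B_\rho(x)}\frac{G(x,y)}{|x-y|^{N+ps}}\,dy\,dx.
\end{equation}
Here $\mathcal D=0$ if $p<2$, while for $p\ge2$
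\[\mathcal D=c\iint_{B\times B}(|\delta U|+|\delta V|)^{p-2}|\delta(\omega\eta)|^2\,d\mu.\]
The function $G\ge0$ satisfies, for some $\vartheta=\vartheta(p)>0$, all $x\in B$, and all measurable $E\subset B$,
\begin{equation}\label{key3}
\int_EG(x,y)\,dy\le C\Big(\int_E\omega\,dy\Big)^\vartheta.
\end{equation}
The constants $c$, $C$ do not depend on $C_0$ or $j$.

To prove this, write $F=a\,\delta z$ with $a\ge0$ symmetric. Where $\delta z=0$ we take $a=(p-1)|\delta U|^{p-2}$ if $p\ge2$, and $a=0$ if $p<2$. By \eqref{ei1}, $a$ is comparable to $(|\delta U|+|\delta V|)^{p-2}$ if $p\ge2$, and $a\le C|\delta U|^{p-2}$ if $p<2$. By \eqref{ei4},
\begin{equation}\label{key4}
F\,\delta(\omega\eta^2)\ge\eps\,a\big(|\delta(\omega\eta)|^2-\omega(x)\omega(y)|\delta\eta|^2\big).
\end{equation}
We call a pair $(x,y)$ \emph{short} if $|x-y|<\rho$, and \emph{long} otherwise. There are three cases.

\begin{itemize}[leftmargin=0.8cm]
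\item \emph{Case $(a)$, $p\ge2$.} Insert \eqref{key4} into \eqref{key1} and divide by $\eps$. As $T\ge C_0\eps$, it remains to estimate $\iint a\,\omega(x)\omega(y)|\delta\eta|^2d\mu$. On long pairs we use $a\le C$, $|\delta\eta|^2\le\eta(x)^2+\eta(y)^2$, and symmetry. This gives the last term of \eqref{key2} with $G=C\omega(y)$, $\vartheta=1$. Next, \eqref{ei3} with $t=\rho^{1-s}$ yields
\[\int_{B\cap B_\rho(x)}a\,|x-y|^2k\,dy\le Ct^2\Gamma(x)+Ct^{2-p}\rho^{p(1-s)}=C\rho^{2(1-s)}(\Gamma(x)+1).\]
Since $2\omega(x)\omega(y)\le\omega(x)^2+\omega(y)^2$, short pairs contribute at most $C4^j\rho^{2(1-s)}Y_j$. We conclude by \eqref{key0}.

\item \emph{Case $(a)$, $p<2$.} Now $T\ge C_0\eps^{p-1}$. The function $F$ has the sign of $\delta z$, and $|F|\le C|\delta z|^{p-1}$. By \eqref{ei5}, the negative part of $\eps^{1-p}F\,\delta(\omega\eta^2)$ is bounded by each of
\[C\big(\omega(x)^p+\omega(y)^p\big)|\delta\eta|^p,\qquad C\big(\omega(x)\eta(x)^2\omega(y)^{p-1}+\omega(y)\eta(y)^2\omega(x)^{p-1}\big).\]
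By the first bound, short pairs contribute at most $C2^{jp}\rho^{p(1-s)}Y_j\le C2^{-j}Y_j$. The second bound, used on long pairs, gives $G=C\omega(y)^{p-1}$. Then \eqref{key3} holds with $\vartheta=p-1$ by H\"older's inequality.

\item \emph{Case $(b)$.} Insert \eqref{key4} into \eqref{key1}, drop the positive term, and divide by $(|\lambda|m)^{p-2}\eps$. Only pairs with $\omega(y)>0$, hence $v(y)>0$, matter. Since $\omega\le v$, for such pairs
\[(|\lambda|m)^{2-p}a\,\omega(y)\le G(x,y):=Cm^{2-p}\Big|\frac{v(x)}{v(y)}-1\Big|^{p-2}\omega(y)^{p-1}.\]
Set $G=0$ where $\omega(y)=0$. Long pairs are treated as in the first case. To check \eqref{key3}, use H\"older's inequality and \eqref{lev1}, with $q=(3-p)/2$ and $\vartheta=(p-1)/(3-p)$. Since $q(1-\vartheta)=2-p$, we get
\[\int_EG\,dy\le Cm^{2-p}\,(m^{-q})^{1-\vartheta}\Big(\int_E\omega^{3-p}\,dy\Big)^\vartheta\le C\Big(\int_E\omega\,dy\Big)^\vartheta.\]
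For short pairs, apply \eqref{lev1} with $q=2-p$ on the balls $B_{2^{-i}\rho}(x)$:
\[\int_{B\cap B_\rho(x)}G(x,y)|x-y|^{2-N-ps}\,dy\le C\sum_{i\ge0}(2^{-i}\rho)^{p(1-s)}\le C\rho^{1-s}.\]
So short pairs contribute at most $C4^j\rho^{1-s}Y_j\le C2^{-j}Y_j$.
\end{itemize}
This proves \eqref{key2}.

\emph{Step 2: iteration.} Let $\eta(x)>0$. The distance of $x$ from $B\setminus B_{R_0}$ is at least $1/8$. For $0\le i<j$, its distance from $B_{R_i}\setminus B_{R_{i+1}}$ is at least $2^{-i-4}\ge\rho_i$. Splitting $B$ into these sets and $B_{R_j}$, we get from \eqref{key3}
\[\int_{B\setminus B_{\rho_j}(x)}\frac{G(x,y)}{|x-y|^{N+ps}}\,dy\le I_j:=C_1\Big(1+\sum_{i=0}^j\rho_i^{-N-ps}\,Y_i^\vartheta\Big).\]
If $C_0\ge1+I_j$, the last term in \eqref{key2} can be absorbed, and $\int\omega\eta^2+\mathcal D\le C2^{-j}Y_j$. For $p\ge2$, apply \eqref{ene1} to $U$ and to $V$ with $\psi=\omega\eta$. In all cases we obtain
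\begin{equation}\label{key5}
C_0\ge1+I_j\quad\Longrightarrow\quad Y_{j+1}\le C_2\,2^{-j}\,Y_j.
\end{equation}
Here $C_1$, $C_2$ do not depend on $C_0$ or $j$, and we may assume $Y_0\le C_2$. Define
\[y_j=C_2^{\,j+1}2^{-j(j-1)/2},\qquad C_0=1+C_1\Big(1+\sum_{i=0}^\infty\rho_i^{-N-ps}\,y_i^\vartheta\Big).\]
The series converges, since $\rho_i$ is geometric and $y_i$ decays faster than any geometric sequence. If $Y_i\le y_i$ for all $i\le j$, then $C_0\ge1+I_j$, and \eqref{key5} gives $Y_{j+1}\le y_{j+1}$. By induction, $Y_j\le y_j\to0$.
\end{proof}

\section{Bounds for positive solutions}\label{sec4}

From now on $k$ satisfies \eqref{ker}. We denote by $\Pc(K)$ the set of all $v\in\X(B_2)$ which vanish in $B_2\setminus\Omega$, solve $Lv=g$ in $\Omega\cap B_2$, and satisfy \eqref{hv}. Constants in this section depend on the data and $K$. In the first two lemmas $\Omega$ may be any open set.

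\begin{lemma}\label{pos}
Let $v\in\Pc(K)$, $x_1\in B_{3/2}$, $r\in(0,1/8]$, and $M=M(v,x_1,r)$. Then:
\begin{enumerate}[label=$(\roman*)$]
\item $P(v,x_1,r)\ge c$ and $v\in\Sc(x_1,r,CM)$; in particular $v\le C$ in $B_{7/4}$;
\item if $B_{2r}(x_1)\subset\Omega$, then $v\ge cM$ in $B_r(x_1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{shift} and \eqref{hv} we have $P(v,x_1,r)\ge c$, that is, $Kr^{ps}\le CM^{p-1}$. So $(i)$ follows from Lemma \ref{sup}.

For $(ii)$, let $x_2\in B_r(x_1)$ and $\rho=\theta r$. By $(i)$ we can fix a small $\theta\in(0,1/2)$ such that $B=B_{2\rho}(x_2)$ carries at most half of the integral $P(v,x_1,r)$. We compare $U=\sigma M$ with $V=v$ in $B$, where $\sigma\in(0,1)$. Both belong to $\Sc(x_2,\rho,CM)$, and $U-V\le\sigma M$. Let $x\in B_{3\rho/2}(x_2)$ satisfy $v(x)<\sigma M$. Then $g(x)\ge-K(\sigma M)^{p-1}$, and by \eqref{ei2}
\[F(x,y)=J(v(y)-v(x))\ge(v(y)/2)^{p-1}-2(\sigma M)^{p-1}.\]
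Since $k(x,y)\ge c(r+|y-x_1|)^{-N-ps}$, we get $\E(x)\ge(c-C\sigma^{p-1})M^{p-1}\rho^{-ps}$. For $\sigma$ small, Proposition \ref{key} $(a)$ gives $v\ge\sigma M$ in $B_\rho(x_2)$.
\end{proof}

The next bound starts the oscillation argument. Its proof follows the use of the exterior mass in \cite{ROS2}, with Proposition \ref{key} in place of the linear comparison argument.

\begin{lemma}\label{start}
Let $v\in\Pc(K)$. Let $u\in\X(B_2)$ vanish in $B_2\setminus\Omega$, solve $Lu=f$ in $\Omega\cap B_2$, and satisfy \eqref{hu}. Then $|u|\le Cv$ in $B_{3/2}$.
\end{lemma}
\begin{proof}
Let $x_1\in B_{3/2}$. By Lemmas \ref{sup} and \ref{pos}, $|u|+v\le C$ in $B_{7/4}$. Fix $\rho\in(0,1/8]$, depending on the data and $K$, such that $B=B_{2\rho}(x_1)$ carries at most half of $P(v,0,1)$. For $\lambda\ge1$, the functions $U=u$ and $V=\lambda v$ belong to $\Sc(x_1,\rho,C\lambda)$, and $U-V\le C$ in $B$.

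Let $x\in B_{3\rho/2}(x_1)$ satisfy $\lambda v(x)<u(x)$, so that $\lambda v(x)\le C$. Then $LV(x)\ge-K(\lambda v(x))^{p-1}\ge-C$, and by \eqref{ei2}
\[F(x,y)\ge(\lambda v(y)/2)^{p-1}-C(1+|u(y)|^{p-1}).\]
Hence $\E(x)\ge c\lambda^{p-1}-C$. Proposition \ref{key} $(a)$ only requires $\E\ge C\lambda^{p-1-p_*}$, so it applies for $\lambda$ large and gives $u\le\lambda v$ in $B_\rho(x_1)$. The same holds for $-u$.
\end{proof}

We now use the geometry of $\Omega$ to compare different scales.

\begin{lemma}\label{sca}
Assume $(H_1)$ or $(H_2)$. Let $v\in\Pc(K)$, $x_0\in\partial\Omega\cap B_1$, and write $P(r)=P(v,x_0,r)$, $M(r)=M(v,x_0,r)$. Then, for $0<r\le R\le1/8$:
\begin{enumerate}[label=$(\roman*)$]
\item there is a ball $\tilde B_r\subset B_r(x_0)\setminus B_{\kappa r/2}(x_0)$ of radius $\kappa r/2$ in which $cM(r)\le v\le CM(r)$;
\item $P(r)\ge c(R/r)^\beta P(R)$, with $\beta>0$ depending on the data and $K$;
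\item for every $\eta\in(0,1)$ there is $\theta\in(0,1)$, depending on the data, $K$, and $\eta$, such that $v\le\eta M(r)$ in $B_{\theta r}(x_0)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a ball of radius $\kappa r$ in $\Omega\cap B_r(x_0)$, and let $\tilde B_r$ be the concentric ball of half the radius. Then $(i)$ follows from Lemma \ref{pos}. By $(i)$,
\[P(r/2)-P(r)\ge cr^{-N-ps}\int_{\tilde B_r}v^{p-1}\,dy\ge cP(r).\]
Iterating, we get $(ii)$.

For $(iii)$, let $A=CM(r)$ be such that $v\in\Sc(x_0,r,A)$. We show that there are $\sigma\in(0,1/2)$ and $\theta_1\in(0,\kappa/4)$ such that, for $\rho\le r$ and $t\in[\eta M(r),A]$,
\begin{equation}\label{sca1}
v\le t\ \text{ in $B_\rho(x_0)$}\quad\Longrightarrow\quad v\le(1-\sigma)t\ \text{ in $B_{\theta_1\rho}(x_0)$.}
\end{equation}
Starting from $t=A$, $\rho=r$, a bounded number of such steps gives $(iii)$.

Set $\rho'=\theta_1\rho$. We have
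\[\|g\|_{L^\infty(\Omega\cap B_\rho(x_0))}+\int_{B_\rho^c(x_0)}\frac{v(y)^{p-1}}{|y-x_0|^{N+ps}}\,dy\le CA^{p-1}\rho^{-ps}.\]
So, if $\theta_1$ is small in terms of $\eta$, then $U=v$ and $V=(1-\sigma)t$ belong to $\Sc(x_0,\rho',Ct)$, with $C$ independent of $\eta$. Also, $U-V\le\sigma t$ in $B=B_{2\rho'}(x_0)$. By the exterior corkscrew condition at scale $4\rho'/\kappa$, the set $B_\rho(x_0)\setminus(\Omega\cup B)$ contains a ball of radius $2\rho'$ within distance $C\rho'$ from $x_0$.

If $v(x)>(1-\sigma)t$, then $F(x,y)\ge J((1-\sigma)t-v(y))$. This is at least $(t/2)^{p-1}$ in that ball, at least $-(\sigma t)^{p-1}$ in the rest of $B_\rho(x_0)$, and at least $-v(y)^{p-1}$ elsewhere. Therefore
\[(\rho')^{ps}\E\ge(c-C\sigma^{p-1})t^{p-1}-C\theta_1^{ps}A^{p-1}\quad\text{in $B_{3\rho'/2}(x_0)\cap\{U>V\}$.}\]
Proposition \ref{key} $(a)$ requires this to exceed $C\sigma^{p_*}t^{p-1}$. Choosing first $\sigma$ and then $\theta_1$ small, we obtain \eqref{sca1}.
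\end{proof}

\section{A monotone solution in the singular case}\label{sec5}

In this section we assume $(H_2)$, and constants depend only on the data. Since only $\Omega\cap B_2$ matters, we take $\Omega=\{x_N>\Psi(x')\}$. We write $k(x,y)=k(x-y)$, where $k$ is even.

Let $L_1$ be the operator with the truncated kernel $k_1(z)=k(z)\chi_{B_6}(z)$. It acts on functions of arbitrary growth, and in particular on $b(x)=e^{x_N}$. For bounded $t$ we have
\[0\ge J(1-e^t)+J(1-e^{-t})\ge-C|t|^p.\]
Removing the pairs with $|x-y|<\eps$ from the weak formulation, using the evenness of $k$, and letting $\eps\to0$, we find $L_1b=-\Theta_0b^{p-1}$ with $0\le\Theta_0\le C$. So, for $\Theta=\Theta_0+1$, the function $b$ solves in $\R^N$ the equation
\begin{equation}\label{aux}
L_1v+\Theta J(v)=b^{p-1}.
\end{equation}
The comparison principle holds for \eqref{aux} in bounded open sets, as is seen by testing with the positive part of the difference. We first build a solution with a weak form of monotonicity.

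\begin{lemma}\label{weak}
Let $\Omega_\infty=\Omega\cap\{|x'|<4\}$. There is $v\in W^{s,p}_{\rm loc}(\R^N)$ with $0\le v\le b$, which vanishes outside $\Omega_\infty$, is continuous and solves \eqref{aux} in $\Omega_\infty$, and satisfies
\begin{equation}\label{weak1}
v(x+he_N)\ge e^hv(x)\quad\text{for all $x\in\R^N$, $h>0$.}
\end{equation}
Moreover, $v_0=v\chi_{B_3}$ belongs to $\Pc(K_0)$, with $K_0$ depending on the data.
\end{lemma}
\begin{proof}
For real $j\ge2$ let $\Omega_j=\Omega_\infty\cap\{x_N<j\}$. Let $v_j$ be the minimizer in $W^{s,p}_0(\Omega_j)$ of the strictly convex, coercive functional
\[\Phi(u)=\frac1p\iint|\delta u|^pk_1(x-y)\,dx\,dy+\frac\Theta p\int|u|^p\,dx-\int b^{p-1}u\,dx.\]
It solves \eqref{aux} in $\Omega_j$. By comparison, $0\le v_j\le b$ and $v_j$ is nondecreasing in $j$. Let $v=\lim_jv_j$.

Testing with $v_j\zeta^p$, for a cut-off function $\zeta$, and using $v_j\le b$, we see that $(v_j)$ is bounded in $W^{s,p}_{\rm loc}(\R^N)$. Hence $J(\delta v_j)\rightharpoonup J(\delta v)$ weakly in $L^{p/(p-1)}(d\mu)$ on bounded sets, and $v$ solves \eqref{aux} in $\Omega_\infty$.

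The nonnegative function $e^{-h}v_{j+h}(\cdot+he_N)$ solves \eqref{aux} in $\Omega_{j+h}-he_N$, which contains $\Omega_j$. So it lies above $v_j$, and \eqref{weak1} follows for a.e.\ $x$. For every $R>1$, $L(v\chi_{B_R})$ differs from $L_1v$ by a bounded function in $B_{R-1}$. By Proposition \ref{known} $(ii)$, $v$ is continuous in $\Omega_\infty$. Setting $v=0$ elsewhere, we get \eqref{weak1} for every $x$.

In $\Omega\cap B_2$ we have
\[Lv_0(x)=L_1v(x)+2\int_{B_3^c}\big[J(v(x))k(x-y)-J(v(x)-v(y))k_1(x-y)\big]\,dy.\]
The integral is nonnegative and bounded, so $-\Theta v^{p-1}\le Lv_0\le C$ there. Also $v_0\le e^3$.

It remains to bound $M(v_0,0,1)$ from below. Let $v_*$ minimize $\Phi$ in $W^{s,p}_0(\Omega\cap B_1)$, so that $0\le v_*\le v$ by comparison. Evaluating $\Phi$ at a small multiple of a bump function supported in a corkscrew ball gives $\Phi(v_*)\le-c$. Hence $\int v_*\ge c$. Since $v_*\le e$, we obtain $\int_{B_1}v^{p-1}\ge c$.
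\end{proof}

Inequality \eqref{weak1} degenerates under rescaling. The exterior excess makes it scale invariant.

\begin{proposition}\label{fund}
There is $m_0\in(0,1)$, depending on the data, such that $v_0$ is $m_0$-increasing in $B_r(x_0)$ for all $x_0\in\partial\Omega\cap B_1$ and $r\in(0,1]$.
\end{proposition}
\begin{proof}
Fix $x_0$, and let $P(r)$, $M(r)$ refer to $v_0$ as in Lemma \ref{sca}. We prove that, for a small $m$, $v$ is $m$-increasing in $B_r(x_0)$ for all $r=2^i$, $i\in\mathbb Z$. The statement then holds with $m_0=m/2$. All constants below are independent of $m$.

For $r\ge m$ the claim follows from \eqref{weak1}. Let $r<m$, and assume the claim for all dyadic radii $R\ge2r$. Fix $h\in(0,r)$, and set
\[t=h/r,\qquad\lambda=e^{mt},\qquad U=\lambda v,\qquad V=v(\cdot+he_N).\]
It suffices to show that $U\le V$ in $B_r(x_0)$; by continuity, an a.e.\ inequality is enough. By \eqref{weak1},
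\begin{equation}\label{fund1}
z=U-V\le(\lambda-1)v\le2mt\,v\quad\text{in $\R^N$.}
\end{equation}
We apply Proposition \ref{key} $(b)$ in $B=B_{2r}(x_0)$ with the kernel $k_1$. The growth of $U$, $V$ is harmless, since setting them to zero outside $B_{10}$ changes nothing in $B_2$. Let $x\in B_{3r/2}(x_0)$ satisfy $z(x)>0$. We estimate three contributions to $\E(x)$.

\emph{Right-hand sides.} By \eqref{aux}, in $\Omega\cap B$ we have $L_1U=f$, $L_1V=g$, with
\[f=\lambda^{p-1}b^{p-1}-\Theta U^{p-1},\qquad g=e^{(p-1)h}b^{p-1}-\Theta V^{p-1}.\]
Since $U(x)>V(x)$, we get $g(x)-f(x)\ge-Cmt\ge-Cmt\,P(r)$.

\emph{Points where $z>0$.} By \eqref{Flow}, \eqref{ei1}, and \eqref{fund1}, $F(x,y)\ge0$ if $z(y)\le0$, and otherwise
\[F(x,y)\ge-Cmt\,|v(x)-v(y)|^{p-2}\,v(y).\]
Split the range of integration into annuli $B_{2R}(x_0)\setminus B_R(x_0)$, with $R$ dyadic and $2r\le R\le4$. On each of them $|x-y|\ge R/4$, and \eqref{lev2} applies in $B_{2R}(x_0)$ by the inductive hypothesis. Moreover
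\[R^{-ps}\sup_{B_{2R}(x_0)}v^{p-1}\le C(r/R)^\beta P(r).\]
For $R\le1/8$ this follows from Lemmas \ref{pos} $(i)$ and \ref{sca} $(ii)$. For larger $R$ it follows from $v\le b$ and $P(r)\ge cr^{-\beta}$. Summing over $R$, we get
\[\int_{B^c}F_-(x,y)\,k_1(x-y)\,dy\le Cm^{p-1}t\,P(r).\]

\emph{Points where $z<0$.} Let $x_1\in\partial\Omega$ satisfy $x_1'=x_0'+4re_1$, and consider the cylinder
\[S=\{y:\ |y'-x_1'|<r,\ |y_N-x_{1,N}|<(\ell+1)r\}\subset B^c.\]
There is $H=H(\ell)\ge2$ such that $S$ and $S+he_N$ lie in $B_{Hr}(x_0)$. We require $Hm\le1/8$, so that $v\le CM(r)$ in this ball. The bottom slab $S\setminus(S+he_N)$ lies outside $\Omega$. The top slab $(S+he_N)\setminus S$ has distance at least $r/(1+\ell)$ from $\Omega^c$, so $v\ge cM(r)$ there by Lemma \ref{pos} $(ii)$. Therefore
\[\int_S(V-v)\,dy=\int_{(S+he_N)\setminus S}v\,dy\ge c\,t\,r^NM(r),\]
and consequently
\[\int_Sz_-\,dy\ge\int_S(V-v)\,dy-(\lambda-1)\int_Sv\,dy\ge(c-Cm)\,t\,r^NM(r).\]
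For $y\in S$ we have $|\delta U|+z_-(y)\le CM(r)$. Since $p<2$, \eqref{Flow} and \eqref{ei1} give $F_+(x,y)\ge cM(r)^{p-2}z_-(y)$. Hence, for $m$ small,
\[\int_SF_+(x,y)\,k_1(x-y)\,dy\ge c\,t\,P(r).\]

Adding up, and using $m\le m^{p-1}$, we find
\[\E(x)\ge(c-Cm^{p-1})\,t\,M(r)^{p-1}r^{-ps}.\]
The function $v$ is $m$-increasing in $B$. By \eqref{fund1}, Proposition \ref{key} $(b)$ with $\eps=2mt$ and $A=CM(r)$ requires only $T\ge Cm^{p-1}tM(r)^{p-1}$. Since $p>1$, this holds if $m$ is small in terms of the data. So $U\le V$ in $B_r(x_0)$, and the induction is complete.
\end{proof}

\section{Oscillation estimate and conclusion}\label{sec6}

We can now estimate the oscillation of the quotient at boundary points. The scheme is that of \cite[Proposition 5.1]{IM}, with $v$ in place of $\dd^s$.

\begin{proposition}\label{osc}
Under $(H_1)$, let $v\in\Pc(K)$. Under $(H_2)$, let $v=v_0$ and $K=K_0$. Let $u$ be as in Theorem \ref{loc}. Then there are $\alpha\in(0,1)$, $C>0$, depending on the data and $K$, such that for all $x_0\in\partial\Omega\cap B_1$ and $r\in(0,1/8]$
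\[\underset{\Omega\cap B_r(x_0)}{\rm osc}\ \frac uv\le Cr^\alpha.\]
\end{proposition}
\begin{proof}
All balls $B_r$ in this proof are centered at $x_0$, and we use the notation of Lemma \ref{sca}. By that lemma we can fix $\theta\in(0,\kappa/4)$ such that
\begin{equation}\label{osc0}
\sup_{B_{2\theta r}}v\le\frac12\inf_{\tilde B_r}v\quad\text{for all $r\le1/8$.}
\end{equation}
By Lemma \ref{start}, $|u|\le C_1v$ in $B_{1/8}$, with $C_1\ge1$. Three parameters
\[\sigma\in(0,1/4],\qquad\alpha\in(0,1)\ \text{ with }\ \alpha\le\frac\beta{2p},\qquad n_0\in\mathbb N\]
will be chosen later, in this order. The constants $c$, $C$ may depend on $\theta$ and $C_1$, but not on these parameters. Set
\[r_n=\theta^n/8,\qquad\eps_n=2C_1\theta^{\alpha(n-n_0)_+}.\]
We construct a nondecreasing sequence $(\lambda_n^-)$ and a nonincreasing sequence $(\lambda_n^+)$ such that
\begin{equation}\label{osc1}
\lambda_n^-v\le u\le\lambda_n^+v\ \text{ in $B_{r_n}$},\qquad\lambda_n^+-\lambda_n^-=\eps_n.
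\end{equation}
This implies the statement. For $n\le n_0$ we take $\lambda_n^\pm=\pm C_1$. Let $n\ge n_0$, and assume \eqref{osc1} for all indices up to $n$.

\emph{Step 1: the comparison function.} Replacing $u$ by $-u$ if necessary, we may assume that
\[u\ge(\lambda_n^-+\eps_n/2)\,v\quad\text{in a set $G\subset\tilde B_{r_n}$ with $|G|\ge|\tilde B_{r_n}|/2$.}\]
One of the two numbers $\lambda_n^-+\sigma\eps_n/2$, $\lambda_n^-+\sigma\eps_n$ has absolute value at least $\sigma\eps_n/4$. Call it $\lambda$, and set
\[\nu=|\lambda|+\eps_n,\qquad W=\eps_n\nu^{p-2}P(r_n).\]
Then $\eps_n\le\nu\le3C_1$ and $\nu\le5|\lambda|/\sigma$. By Lemma \ref{sca} $(ii)$ and $\alpha p\le\beta/2$,
\begin{equation}\label{osc2}
P(r_{n-i})\le C\theta^{\beta i}P(r_n)\quad(0\le i\le n),\qquad W\ge c\,\theta^{\alpha pn}\theta^{-\beta n}\ge c\,\theta^{-\beta n_0/2}.
\end{equation}
We will compare $U=\lambda v$ with $V=u$ in $B=B_{2r_{n+1}}$. By monotonicity of the sequences,
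\[\lambda_n^--\lambda_{n-i}^-\le\eps_{n-i}-\eps_n\le(\theta^{-\alpha i}-1)\eps_n.\]
So, with $t_i=\sigma+\theta^{-\alpha i}-1\le\theta^{-\alpha i}$, we have for $0\le i\le n$
\begin{equation}\label{osc3}
z=U-V\le t_i\eps_nv,\qquad|u|\le\theta^{-\alpha i}\nu v,\qquad v\le CM(r_{n-i})\qquad\text{in $B_{r_{n-i}}$.}
\end{equation}

\emph{Step 2: the exterior excess.} Let $x\in B_{3r_{n+1}/2}$ satisfy $z(x)>0$. The set $G$ lies in $B^c$. For $y\in G$ we have $z(y)\le-\eps_nv(y)/4$, and by \eqref{osc0}
\[|\lambda|v(y)/2\le|\delta U|\le|\lambda|v(y).\]
By \eqref{Flow} and \eqref{ei1}, $F(x,y)\ge c\,\eps_n\nu^{p-2}v(y)^{p-1}$. So Lemma \ref{sca} $(i)$ gives
\begin{equation}\label{osc4}
\int_GF(x,y)\,k(x,y)\,dy\ge cW.
\end{equation}
To bound the negative part of $F$, set $Z_0=B_{r_n}\setminus B$ and $Z_i=B_{r_{n-i}}\setminus B_{r_{n-i+1}}$ for $1\le i\le n$. For $y\in Z_i$ we have $|x-y|\ge cr_{n-i}$. By \eqref{Flow}, \eqref{osc3}, and \eqref{ei1}, $F_-(x,y)=0$ if $v(y)=0$, and otherwise
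\[F_-(x,y)\le Ct_i\eps_nv(y)\big(|\lambda||v(x)-v(y)|+t_i\eps_nv(y)\big)^{p-2}.\]
There are two cases.
\begin{itemize}[leftmargin=1cm]
\item[$(a)$] If $p\ge2$, the expression in parentheses is at most $C\theta^{-\alpha i}\nu M(r_{n-i})$. Hence
\[\int_{Z_i}F_-\,k\,dy\le Ct_i\,\theta^{-\alpha(p-2)i}\,\eps_n\nu^{p-2}P(r_{n-i}).\]
\item[$(b)$] If $p<2$, we drop the second term in parentheses. By Proposition \ref{fund}, we can use \eqref{lev2} in $B_{r_{n-i}}$. Hence
\[\int_{Z_i}F_-\,k\,dy\le Ct_i\,\eps_n|\lambda|^{p-2}P(r_{n-i})\le Ct_i\,\sigma^{p-2}\eps_n\nu^{p-2}P(r_{n-i}).\]
\end{itemize}
In both cases, by \eqref{osc2} the integral over $Z_i$ is at most $C\sigma^{p_*-1}t_i\,\theta^{\beta i/2}\,W$. Set
\[S(\alpha)=\sum_{i\ge0}(\theta^{-\alpha i}-1)\,\theta^{\beta i/2},\]
and note that $S(\alpha)\to0$ as $\alpha\to0$. The right-hand sides of the equations and the integral over $B_{r_0}^c$ are bounded by a constant, by \eqref{hu}, \eqref{hv}, and $|\lambda|\le C_1$. Together with \eqref{osc4}, this gives
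\begin{equation}\label{osc5}
\E(x)\ge\big(c_1-C\sigma^{p_*}-C\sigma^{p_*-1}S(\alpha)\big)W-C
\end{equation}
for some $c_1>0$.

\emph{Step 3: the required threshold.} We claim that, if $W\ge1$, Proposition \ref{key} applies at radius $r_{n+1}$ as soon as
\begin{equation}\label{osc6}
\E\ge C_2\,\sigma^{p_*}W\quad\text{in $B_{3r_{n+1}/2}\cap\{z>0\}$,}
\end{equation}
with $C_2$ independent of $\sigma$, $\alpha$, $n_0$. Note that $r_{n+1}^{ps}W=\theta^{ps}\eps_n\nu^{p-2}M(r_n)^{p-1}$.
\begin{itemize}[leftmargin=1cm]
\item[$(a)$] Let $p\ge2$. We have $1\le W\le\nu^{p-1}P(r_n)$. By \eqref{osc2} and \eqref{osc3},
\[P(u,x_0,r_{n+1})\le C\nu^{p-1}\sum_{i=0}^n\theta^{-\alpha(p-1)i}P(r_{n-i})+C\le C\nu^{p-1}P(r_n).\]
The right-hand sides of the equations for $U$ and $V$ obey the same bound. Hence $U,V\in\Sc(x_0,r_{n+1},A)$ with $A=C\nu M(r_n)$. Also $z\le\eps:=C\sigma\eps_nM(r_n)$ in $B$. So $A^{p-2}\eps\le C\sigma\,r_{n+1}^{ps}W$, and we use Proposition \ref{key} $(a)$.
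\item[$(b)$] Let $p<2$. Then $v$ is $m_0$-increasing in $B$, where $v\le A:=CM(r_n)$ and $z\le\sigma\eps_nv$. Since $|\lambda|\ge\sigma\nu/5$,
\[(|\lambda|m_0)^{p-2}\sigma\eps_nA^{p-1}\le C\sigma^{p-1}r_{n+1}^{ps}W,\]
and we use Proposition \ref{key} $(b)$.
\end{itemize}

\emph{Step 4: choice of the parameters.} With $C$ as in \eqref{osc5}, choose $\sigma$ so that $(C+C_2)\sigma^{p_*}\le c_1/4$. Next choose $\alpha$ so small that
\[C\sigma^{p_*-1}S(\alpha)\le c_1/4,\qquad1-\theta^\alpha\le\sigma/2.\]
Finally, by \eqref{osc2}, choose $n_0$ so large that $W\ge\max\{1,4C/c_1\}$. None of these choices depends on $n$, $u$, or $x_0$. Now \eqref{osc5} implies \eqref{osc6}, and we conclude that
\[u\ge\lambda v\ge(\lambda_n^-+\sigma\eps_n/2)\,v\quad\text{in $B_{r_{n+1}}$.}\]
Thus \eqref{osc1} holds at step $n+1$ with $\lambda_{n+1}^+=\lambda_n^+$ and $\lambda_{n+1}^-=\lambda_n^-+(1-\theta^\alpha)\eps_n$.
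\end{proof}

The main results follow by combining this with the interior estimate.

\begin{proof}[Proof of Theorem \ref{loc}]
Positivity of $v$ follows from Lemma \ref{pos} $(ii)$. Assume first that $v$ is as in Proposition \ref{osc}, and set $q=u/v$. By Lemma \ref{start}, $|q|\le C$ in $\Omega\cap B_{3/2}$.

Let $x,y\in\Omega\cap B_{1/2}$ and $d=\dd(x)<1/2$. A boundary point nearest to $x$ lies in $B_1$. By Proposition \ref{osc} and the bound on $q$,
\begin{equation}\label{fin1}
|q(x)-q(y)|\le C(d+|x-y|)^\alpha.
\end{equation}
Next let $r=d/4$ and $M=M(v,x,r)$. By Lemma \ref{pos}, $cM\le v\le CM$ in $B_r(x)$, and $r^{ps}\le CM^{p-1}$. Since $|u|\le Cv$ in $B_{3/2}$ and $M(u,0,1)\le1$, we also have $M(u,x,r)\le CM$. Applying Proposition \ref{known} $(ii)$ to $u$ and to $v$, we get
\begin{equation}\label{fin2}
|q(x)-q(y)|\le C(|x-y|/d)^\gamma\quad\text{if $|x-y|<d/8$.}
\end{equation}
Use \eqref{fin2} if $|x-y|<d^2/8$, and \eqref{fin1} otherwise. This gives
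\[|q(x)-q(y)|\le C|x-y|^{\min\{\alpha,\gamma\}/2},\]
which proves the theorem under $(H_1)$.

Under $(H_2)$, let $v\in\Pc(K)$ be arbitrary. Both $u$ and $K^{-\max\{1,1/(p-1)\}}v$ satisfy \eqref{hu}. By what we just proved, $u/v_0$ and $v/v_0$ are bounded in a H\"older space. By Lemma \ref{start}, applied to a fixed multiple of $v_0$, we have $v/v_0\ge c$. We conclude by writing $u/v=(u/v_0)/(v/v_0)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{bhp}]
Normalize $M(u,0,1)=M(v,0,1)=1$, and apply Theorem \ref{loc} with $K=1$ to both $u/v$ and $v/u$. Then $u/v$ is H\"older continuous and bounded between two positive constants.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By homogeneity, assume $\|f\|_{L^\infty(\Omega)}=1$. By weak comparison, $|u|\le\tau$. Cover $\partial\Omega$ by finitely many balls $B_{R/2}(x_i)$, with $x_i\in\partial\Omega$, such that $\Omega\cap B_{2R}(x_i)$ is a Lipschitz epigraph in suitable coordinates. After a rigid motion and a dilation, $\tau\in\Pc(K)$ with $K=K(N,p,s,\Omega)$, and a fixed multiple of $u$ satisfies \eqref{hu}. Theorem \ref{loc} gives the estimate in each $\Omega\cap B_{R/2}(x_i)$.

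The remaining part of $\Omega$ is compact. In a neighborhood of it, $\tau\ge c$ by Lemma \ref{pos} $(ii)$, applied after rescaling to balls contained in $\Omega$. There $u$ and $\tau$ are H\"older continuous, with the required bounds, by Lemma \ref{sup} and Proposition \ref{known} $(ii)$.
\end{proof}

Finally, we justify the two applications in Section \ref{sec1}. For $(a)$, let $u$, $v$ be two such solutions, and assume $0\in\partial\Omega$. Corollary \ref{bhp}, rescaled to $B_{2R}$, bounds $|\log(u/v)(x)-\log(u/v)(y)|$ by $C(|x-y|/R)^\alpha$ for fixed $x,y\in\Omega$ and large $R$. Letting $R\to\infty$ shows that $u/v$ is constant. In $(b)$, compactness follows from Theorem \ref{main} and the Arzel\`a--Ascoli theorem. If $u\ge0$ is nontrivial and $f\ge-Cu^{p-1}$, then after rescaling $u\in\Pc(K)$ for some $K$, in each ball of a finite covering of $\overline\Omega$. Lemma \ref{start} gives $\tau\le Cu$, so $u/\tau$ is positive on $\overline\Omega$.

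\appendix

\section{Some elementary inequalities}\label{appa}

Here $c$, $C$ depend only on $p$.
\begin{itemize}[leftmargin=0.8cm]
\item For $a\in\R$ and $b>0$,
\begin{equation}\label{ei1}
c\,b(|a|+b)^{p-2}\le J(a+b)-J(a)\le C\,b(|a|+b)^{p-2}.
\end{equation}
By homogeneity we may take $|a|+b=1$. The difference quotient of $J$ extends to a positive continuous function on the compact set $\{|a|+b=1,\ b\ge0\}$. Since $J$ is odd, the same bounds hold for $J(a)-J(a-b)$.

\item For $a,b\ge0$,
\begin{equation}\label{ei2}
J(a-b)\ge(a/2)^{p-1}-2b^{p-1}.
\end{equation}
If $a\ge2b$, use $a-b\ge a/2$. Otherwise use $J(a-b)\ge-b^{p-1}$ and $a/2\le b$.

\item For $p\ge2$, $a,b\ge0$, and $t>0$,
\begin{equation}\label{ei3}
a^{p-2}b^2\le t^2a^p+t^{2-p}b^p.
\end{equation}
The first term suffices if $b\le ta$, and the second otherwise.

\item Let $z_1,z_2\in\R$, $w_i=(z_i)_+$, $\eta_1,\eta_2\in[0,1]$, and $\Delta=w_1\eta_1^2-w_2\eta_2^2$. Then
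\begin{equation}\label{ei4}
(z_1-z_2)\Delta\ge(w_1\eta_1-w_2\eta_2)^2-w_1w_2(\eta_1-\eta_2)^2.
\end{equation}
The right-hand side equals $(w_1-w_2)\Delta$. The difference of the two sides is $(z_2)_-w_1\eta_1^2+(z_1)_-w_2\eta_2^2\ge0$.

\item With the same notation, let $1<p<2$ and $(z_1-z_2)\Delta<0$. Then
\begin{equation}\label{ei5}
|z_1-z_2|^{p-1}|\Delta|\le\min\big\{4(w_1^p+w_2^p)|\eta_1-\eta_2|^p,\ w_1^{p-1}w_2\eta_2^2+w_2^{p-1}w_1\eta_1^2\big\}.
\end{equation}
By symmetry assume $z_1>z_2$ and $\Delta<0$. Then $w_1>w_2>0$, $\eta_1<\eta_2$, and $z_1-z_2=w_1-w_2$. The second bound follows from $w_1-w_2\le w_1$ and $|\Delta|\le w_2\eta_2^2$. For the first, $\Delta<0$ gives
\[w_1-w_2\le w_1\frac{\eta_2^2-\eta_1^2}{\eta_2^2}\le\frac{2w_1(\eta_2-\eta_1)}{\eta_2},\qquad|\Delta|\le w_2(\eta_2^2-\eta_1^2)\le2w_1\eta_2(\eta_2-\eta_1),\]
and we use $\eta_2^{2-p}\le1$.
\end{itemize}

\end{document}
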